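\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\MM}{\mathbb M}
\newcommand{\UU}{\mathcal U}
\newcommand{\fU}{\mathfrak U}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ra}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{rem}[theorem]{Remark}

\title[A zero-two law for approximate representations]{A zero-two law for approximate representations and the rate of Ulam stability}
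\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for $\eps\le 1/100$, the operator norm distance from a finite-dimensional unitary $\eps$-representation of an arbitrary group to the set of representations is either at most $4\eps$ or at least $2-50\eps^2$. We deduce that uniform stability with respect to any family of submultiplicative norms always holds with a linear estimate, which settles a problem raised by Glebsky, Lubotzky, Monod and Rangarajan. Moreover, Ulam stability implies stability for all such norms, while stability for all Schatten $p$-norms with $p<\infty$ does not imply Ulam stability.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Stability theorems}

Ulam \cite{ulam} asked when a map between groups that is almost multiplicative must be close to a homomorphism. We consider this problem for maps from a group $G$ to the unitary group $\UU_n$ of the matrix algebra $\MM_n$. Given a unitarily invariant norm $\Vert\cdot\Vert$ on $\MM_n$ and maps $\ph,\psi\colon G\to\MM_n$, put
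\[
\df(\ph)=\sup_{g,h\in G}\Vert\ph(gh)-\ph(g)\ph(h)\Vert,\qquad
\dist(\ph,\psi)=\sup_{g\in G}\Vert\ph(g)-\psi(g)\Vert,
\]
and let $D(\ph)$ be the infimum of $\dist(\ph,\rho)$ over all representations $\rho\colon G\to\UU_n$. For the operator norm we write $\df_\op$, $\dist_\op$ and $D_\op$. An \emph{$\eps$-representation} is a map $\ph\colon G\to\UU_n$ with $\df_\op(\ph)\le\eps$. Note that $D_\op(\ph)\le2$ for every unitary-valued map.

\begin{defi}
Let $\fU$ be a family of unitary groups $\UU_n$, each equipped with a submultiplicative, unitarily invariant norm on $\MM_n$. The group $G$ is \emph{$\fU$-stable} if for every $\delta>0$ there is $\eps>0$ such that $\df(\ph)\le\eps$ implies $D(\ph)\le\delta$ for all maps $\ph$ from $G$ to a member of $\fU$. It is $\fU$-stable \emph{with a linear estimate} if there are $\eps_0,C>0$ such that $\df(\ph)\le\eps_0$ implies $D(\ph)\le C\df(\ph)$. If $\fU$ consists of all $\UU_n$ with the operator norm, a $\fU$-stable group is called \emph{Ulam stable}.
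\end{defi}

The basic positive result is the following, which we only need in finite dimensions.

\begin{theorem}[Kazhdan, \cite{kaz}]\label{kazhdan}
Let $G$ be a countable amenable group and let $\ph\colon G\to\UU_n$ satisfy $\df_\op(\ph)<\eps<\frac1{200}$. Then $D_\op(\ph)\le2\eps$.
\end{theorem}

According to the recent preprint \cite{oai}, the version of this theorem for arbitrary Hilbert spaces characterizes amenability. In finite dimensions there are many more stable groups. Burger, Ozawa and Thom \cite{bot} proved that $\mathrm{SL}_n(\ZZ)$ is Ulam stable for $n\ge3$. Glebsky, Lubotzky, Monod and Rangarajan \cite{glmr} developed asymptotic cohomology and used it to prove $\fU$-stability for a large class of higher rank lattices. Fournier-Facio and Rangarajan \cite{fr} applied this theory to lamplighters and Thompson's groups.

Asymptotic cohomology detects exactly the stability with a linear estimate, and the permanence properties in \cite{fr} are proved for that notion. The possibility of stability with a non-linear estimate is among the open problems in the concluding section of \cite{glmr}. We state it as follows.

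\begin{question}\label{linq}
Is every $\fU$-stable group $\fU$-stable with a linear estimate?
\end{question}

For pointwise stability in permutations the analogous question has a negative answer: the rate is not linear for $\ZZ^2$ \cite{bm}, and it can be arbitrarily poor \cite{brad}. As far as we know, the only general result on Question \ref{linq} concerns dimension one.

\begin{theorem}[Glebsky-Lubotzky-Monod-Rangarajan, {\cite[Section 1]{glmr}}]\label{uone}
Let $G$ be a group. Suppose that there is $c<\sqrt3$ such that $D_\op(\ph)\le c$ for every $\ph\colon G\to\UU_1$ of sufficiently small defect. Then $G$ is $\{\UU_1\}$-stable with a linear estimate.
\end{theorem}

The proof turns the defect into a real bounded $2$-cocycle by taking logarithms, which requires the target to be abelian.

One can also ask how badly stability can fail. This is measured by the invariant
\[
\kappa(G)=\lim_{\eps\to0}\ \sup\{D_\op(\ph)\mid n\ge1,\ \ph\colon G\to\UU_n,\ \df_\op(\ph)\le\eps\},
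\]
introduced in \cite{bot} under the name $\df^{fd}(G)$. Kazhdan \cite{kaz} showed that $\kappa\ge\frac1{10}$ for surface groups of genus at least two. It is shown in \cite{bot} that $\kappa\ge\sqrt3$ for groups with a non-trivial quasimorphism, and a construction of Rolli \cite{rolli} gives $\kappa=2$ for the free group of rank two.

\subsection{A zero-two law}

We answer Question \ref{linq} affirmatively and show that $\kappa$ only takes the values $0$ and $2$. Both facts come from a statement about a single map, in which nothing is assumed about the group.

\begin{theorem}\label{zerotwo}
Let $G$ be a group, let $0<\eps\le\frac1{100}$ and let $\ph\colon G\to\UU_n$ be an $\eps$-representation. Then either
\[
D_\op(\ph)\ge2-50\eps^2,
\]
or there is a representation $\rho\colon G\to\UU_n$ such that
\[
\dist(\ph,\rho)\le4\df(\ph)
\]
for every unitarily invariant norm on $\MM_n$.
\end{theorem}

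The orders of magnitude in both alternatives are optimal (Remark \ref{sharp}). A similar dichotomy, with $1$ in place of $2$, holds for the distance to compressions of representations on arbitrary Hilbert spaces (Theorem \ref{zeroone}). In Section \ref{stab} we deduce that a $\fU$-stable group always satisfies a linear estimate with $C=4$, and that an Ulam stable group is $\fU$-stable for every $\fU$. We also construct a group which is stable for each Schatten $p$-norm with $p<\infty$ but is not Ulam stable.

Let us outline the proof. Theorem \ref{kazhdan} is proved by averaging over $G$. Since we have no invariant mean, we construct a compact group over which to average. If $\ph$ is at distance less than $2-50\eps^2$ from a representation, then the spectrum of $\ph$ avoids an arc around $-1$ on a Bohr neighbourhood of the identity. This is all that we retain from that representation. By following the powers of an element, as in the classical arguments about small subgroups, we show that on a smaller Bohr neighbourhood $\ph$ is either very close to $1$ or separated from $1$ by a gap. The elements of the first kind define a precompact group topology on $G$, and $\ph$ is close to a function on the completion.

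From there we use known tools. Averaging gives a positive definite map, as observed by Shtern \cite{shtern}. We dilate this map and cut the dilation down by a spectral projection, following De Chiffre, Ozawa and Thom \cite{dot}; a related cutting argument appears in \cite{bot}. The opposite passage, from Kazhdan's theorem to Bohr neighbourhoods, is used by Conant, Hrushovski and Pillay \cite{chp}.

\section{Preliminaries}\label{prel}

Unless otherwise stated, groups are discrete and of any cardinality. Compact groups are Hausdorff and carry their normalized Haar measure. The letter $\pi$ always denotes the number.

A unitarily invariant norm on $\MM_n$ satisfies
\begin{gather}
\Vert T^*\Vert=\Vert T\Vert,\qquad\Vert RTS\Vert\le\Vert R\Vert_\op\Vert T\Vert\Vert S\Vert_\op,\tag{N1}\label{n1}\\
0\le R\le S\ \Longrightarrow\ \Vert R\Vert\le\Vert S\Vert,\tag{N2}\label{n2}\\
\Vert S^*T\Vert\le\tfrac12(\Vert S^*S\Vert+\Vert T^*T\Vert);\tag{N3}\label{n3}
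\end{gather}
see for instance \cite[Section 2]{dot}. We record two consequences.

\begin{lemma}\label{norms}
Let $\Vert\cdot\Vert$ be a unitarily invariant norm on $\MM_n$.
\begin{enumerate}
\item If $X\colon\CC^n\to\mathcal H$ is a linear map into a Hilbert space and $C$ is a contraction on $\mathcal H$, then $\Vert X^*CX\Vert\le\Vert X^*X\Vert$.
\item If $\Vert\cdot\Vert$ is submultiplicative, then $\Vert T\Vert_\op\le\Vert T\Vert$ for all $T\in\MM_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the polar decomposition, $X^*CX=|X|C'|X|$ for a contraction $C'\in\MM_n$. Apply \eqref{n3} with $S=|X|$ and $T=C'|X|$, and use \eqref{n2} together with $T^*T\le X^*X$. This proves (1). For (2), let $E$ be a rank one projection. Then $\Vert E\Vert\le\Vert E\Vert^2$, so $\Vert E\Vert\ge1$. The singular value decomposition and \eqref{n1} give $\Vert T\Vert\ge\Vert T\Vert_\op\Vert E\Vert$.
\end{proof}

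It is convenient to measure unitaries by angles. For $U\in\UU_n$, let $\ell(U)$ be the largest $|t|$ such that $t\in[-\pi,\pi]$ and $e^{it}$ is an eigenvalue of $U$. Equivalently, $\ell(U)$ is the maximum of the spherical distance $\arccos\Ra\langle U\xi,\xi\rangle$ over all unit vectors $\xi$. Hence $d(U,V)=\ell(U^*V)$ is a bi-invariant metric on $\UU_n$, and
\[
\Vert U-V\Vert_\op=2\sin(d(U,V)/2).
\]

\begin{lemma}\label{angles}
Let $0<\eps\le\frac1{100}$ and let $\ph\colon G\to\UU_n$ be an $\eps$-representation. Put $\alpha=2\arcsin(\eps/2)$ and $a(g)=\ell(\ph(g))$. Then $\alpha\le1.01\eps$, and for all $g,h\in G$ we have
\begin{gather}
|a(gh)-a(g)|\le a(h)+\alpha,\tag{A1}\label{a1}\\
a(g^{-1}h)\le d(\ph(g),\ph(h))+\alpha,\tag{A2}\label{a2}\\
a(g^{-1})\le a(g)+2\alpha,\qquad a(hgh^{-1})\le a(g)+2\alpha,\tag{A3}\label{a3}\\
a(g^2)\ge2a(g)-\alpha\quad\text{if }a(g)\le\pi/2.\tag{A4}\label{a4}
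\end{gather}
\end{lemma}

\begin{proof}
The bound on $\alpha$ is elementary. We have $d(\ph(gh),\ph(g)\ph(h))\le\alpha$ for all $g,h$. This gives \eqref{a1}, and it gives \eqref{a2} when applied to $h=g(g^{-1}h)$. Taking $g=h=e$ shows that $a(e)\le\alpha$, so the first half of \eqref{a3} is \eqref{a2} with $h=e$. The second half holds because $\ph(hgh^{-1})\ph(h)$ and $\ph(h)\ph(g)$ are both within $\alpha$ of $\ph(hg)$. Finally, $\ell(U^2)=2\ell(U)$ when $\ell(U)\le\pi/2$, which gives \eqref{a4}.
\end{proof}

\begin{defi}
A subset $B\subseteq G$ is a \emph{Bohr neighbourhood} if $B\supseteq\sigma^{-1}(O)$ for some homomorphism $\sigma$ from $G$ to a compact group and some neighbourhood $O$ of the identity in that group. A subset $B$ is \emph{syndetic} if $G=FB$ for a finite set $F$.
\end{defi}

Bohr neighbourhoods are syndetic, and they are closed under finite intersections. If $B$ is a Bohr neighbourhood, then so is $\{g\mid g^i\in B\}$ for each $i\in\ZZ$, and there is a Bohr neighbourhood $B'$ with $B'B'\subseteq B$. We will produce new Bohr neighbourhoods by means of the following classical fact.

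\begin{lemma}[Weil, \cite{weil}]\label{weil}
Let $\mathcal N$ be a family of symmetric, conjugation invariant, syndetic subsets of $G$ which is closed under finite intersections. Suppose that for every $N\in\mathcal N$ there is $N'\in\mathcal N$ with $N'N'\subseteq N$. Then every member of $\mathcal N$ is a Bohr neighbourhood.
\end{lemma}

\begin{proof}
The family $\mathcal N$ is a base at the identity for a group topology on $G$, which is precompact because the members of $\mathcal N$ are syndetic. The Hausdorff completion of a precompact group is a compact group, and the topology of $G$ is induced by the canonical homomorphism into it.
\end{proof}

The next lemma is a standard description of weak mixing. It is only needed for Theorem \ref{zeroone}.

\begin{lemma}\label{mixing}
Let $\lambda$ be a unitary representation of $G$ without non-zero finite-dimensional subrepresentations. For all vectors $\xi_1,\dots,\xi_r$ and all $\eta>0$ there is $y\in G$ with $|\langle\lambda(y)\xi_i,\xi_j\rangle|\le\eta$ for all $i,j$.
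\end{lemma}

\begin{proof}
Suppose not, and let $R=\sum_i\langle\,\cdot\,,\xi_i\rangle\xi_i$. Then
\[
\Tr(\lambda(y)R\lambda(y)^*R)=\sum_{i,j}|\langle\lambda(y)\xi_i,\xi_j\rangle|^2\ge\eta^2,\qquad y\in G.
\]
In the Hilbert-Schmidt operators, the element of least norm in the closed convex hull of $\{\lambda(y)R\lambda(y)^*\mid y\in G\}$ is therefore non-zero. It is positive and commutes with $\lambda$. Its eigenspace for a non-zero eigenvalue is a finite-dimensional subrepresentation, a contradiction.
\end{proof}

We finish this section with the averaging step. The method is that of \cite{dot}. We give the proof because we need a single representation, of the original dimension, that works for all norms.

\begin{prop}\label{round}
Let $\sigma\colon G\to K$ be a homomorphism with dense image in a compact group. Let $\ph\colon G\to\UU_n$ be a map and let $f\colon K\to\UU_n$ be a Borel map with finite range. For a unitarily invariant norm put
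\[
\delta=\sup_{g\in G,\ y\in K}\Vert f(\sigma(g)y)-\ph(g)f(y)\Vert,
\]
and let $\delta_\op$ be the same quantity for the operator norm. If $\delta_\op\le\frac12$, there is a representation $\rho\colon G\to\UU_n$ such that
\[
\dist(\ph,\rho)\le(1+6\delta_\op)\delta
\]
for every unitarily invariant norm.
\end{prop}

\begin{proof}
Let $\lambda$ be the left regular representation of $K$ on $L^2(K,\CC^n)$. Define an isometry $V\colon\CC^n\to L^2(K,\CC^n)$ by $(V\xi)(y)=f(y)^*\xi$. The continuous map
\[
\psi(x):=V^*\lambda(x)V=\int_Kf(xy)f(y)^*\,dy
\]
satisfies $\Vert\psi(\sigma(g))-\ph(g)\Vert\le\delta$. For $x=\sigma(g)$, write $E(y)=f(xy)f(y)^*-\ph(g)$. Since $f$ is unitary-valued, expanding the product gives
\[
\int_KE(y)E(y)^*\,dy=1-\psi(x)\psi(x)^*+(\psi(x)-\ph(g))(\psi(x)-\ph(g))^*.
\]
As $1-\psi(x)\psi(x)^*\ge0$, it follows from \eqref{n1} and \eqref{n2} that
\begin{equation}\label{variance}
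\Vert1-\psi(x)\psi(x)^*\Vert\le\delta_\op\delta.
\end{equation}
By density, \eqref{variance} holds for all $x\in K$.

Put $P=VV^*$ and
\[
A=\int_K\lambda(x)P\lambda(x)^*\,dx,\qquad Q=\chi_{[1/2,1]}(A).
\]
Then $0\le A\le1$, and $A$ and $Q$ commute with $\lambda$. The operator norm case of \eqref{variance} says that $\Vert V^*\lambda(x)(1-P)\Vert_\op^2\le\delta_\op^2$ for all $x$. Hence, if $P\zeta=0$, then
\[
\langle A\zeta,\zeta\rangle=\int_K\Vert V^*\lambda(x)^*\zeta\Vert^2\,dx\le\tfrac14\Vert\zeta\Vert^2 .
\]
Thus $P$ is injective on the range of $Q$, and $Q$ has rank at most $n$.

Let $Z=V^*(1-Q)V\in\MM_n$. Since $1-Q\le2(1-A)$, we have
\[
0\le Z\le2\int_K\big(1-\psi(x)\psi(x)^*\big)\,dx,
\]
so $\Vert Z\Vert\le2\delta_\op\delta$ by \eqref{n2} and \eqref{variance}. In particular $\Vert Z\Vert_\op\le\frac12$, and $T=(1-Z)^{1/2}$ is invertible. The map $W=QVT^{-1}$ is an isometry from $\CC^n$ into the range of $Q$, and it is onto by the rank bound. Therefore $\rho_0(x)=W^*\lambda(x)W$ is a representation of $K$ on $\CC^n$, and
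\[
\psi(x)=T\rho_0(x)T+V^*(1-Q)\lambda(x)(1-Q)V.
\]
The last term has norm at most $\Vert Z\Vert$ by Lemma \ref{norms}(1). Since $0\le1-T\le Z$, we also have $\Vert T\rho_0(x)T-\rho_0(x)\Vert\le2\Vert Z\Vert$. So $\Vert\psi(x)-\rho_0(x)\Vert\le6\delta_\op\delta$. The representation $\rho=\rho_0\circ\sigma$ does not depend on the norm and has the required property.
\end{proof}

\section{The main theorem}

The results of the introduction rest on the following criterion.

\begin{theorem}\label{main}
Let $G$ be a group, let $0<\eps\le\frac1{100}$ and let $\ph\colon G\to\UU_n$ be an $\eps$-representation. Assume that there is a Bohr neighbourhood $B_0\subseteq G$ such that
\[
\ell(\ph(g))\le\pi-14\eps,\qquad g\in B_0.
\]
Then there is a representation $\rho\colon G\to\UU_n$ such that $\dist(\ph,\rho)\le4\df(\ph)$ for every unitarily invariant norm on $\MM_n$.
\end{theorem}

The assumption says that, for $g\in B_0$, no eigenvalue of $\ph(g)$ lies in the open arc of length $28\eps$ centred at $-1$. It is also necessary for the conclusion, since a representation is as close to $1$ as we like on a suitable Bohr neighbourhood. No bound on the size of $B_0$ is required. The neighbourhoods constructed below depend on $n$ and $\ph$ in an uncontrolled way, but they do not enter the final estimate.

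\begin{proof}[Proof of Theorem \ref{main}]
Let $\alpha$ and $a$ be as in Lemma \ref{angles}.

\smallskip
\emph{Step 1: a gap.} Choose $j\ge1$ with $2^j\alpha>\pi$, and consider the Bohr neighbourhood
\[
W=\{g\in G\mid g^i\in B_0\text{ for }1\le i\le2^{j+1}\}.
\]
We claim that
\begin{equation}\label{gap}
g\in W\text{ and }a(g)\le5\alpha\quad\Longrightarrow\quad a(g)\le2\alpha.
\end{equation}
Suppose that $g\in W$ and $2\alpha<a(g)\le5\alpha$. If $a(g^i)\le\pi/2$ for all $1\le i\le2^j$, then $j$ applications of \eqref{a4} give
\[
a(g^{2^j})-\alpha\ge2^j(a(g)-\alpha)>\pi,
\]
which is impossible. Let $k+1\le2^j$ be the least positive integer with $a(g^{k+1})>\pi/2$. We have $k\ge1$ because $5\alpha<\pi/2$. By \eqref{a1},
\[
\pi/2\ge a(g^k)\ge a(g^{k+1})-a(g)-\alpha>\pi/2-6\alpha.
\]
Now \eqref{a4} gives $a(g^{2k})>\pi-13\alpha>\pi-14\eps$. Since $g^{2k}\in B_0$, this contradicts the assumption, and \eqref{gap} follows.

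\smallskip
\emph{Step 2: a new Bohr neighbourhood.} We show that
\[
B_1=\{g\in G\mid a(g)\le2\alpha\}
\]
is a Bohr neighbourhood. Choose a homomorphism $\tau\colon G\to L$ to a compact group and a neighbourhood $O_0$ of the identity with $\tau^{-1}(O_0)\subseteq W$. Let $\mathcal O$ be the family of symmetric, conjugation invariant neighbourhoods of the identity of $L$ contained in $O_0$. It is a neighbourhood base because $L$ is compact. For $O\in\mathcal O$ put
\[
N_O=\tau^{-1}(O)\cap B_1=\{g\in\tau^{-1}(O)\mid a(g)\le5\alpha\},
\]
where the second equality is \eqref{gap}. We check the hypotheses of Lemma \ref{weil}.

Clearly $N_O\cap N_{O'}=N_{O\cap O'}$. By \eqref{a3}, the function $a$ is at most $4\alpha$ on inverses and conjugates of elements of $N_O$. So $N_O$ is symmetric and conjugation invariant. By \eqref{a1}, $a$ is at most $5\alpha$ on $B_1B_1$. So $N_{O'}N_{O'}\subseteq N_O$ whenever $O'O'\subseteq O$. Finally, by compactness of $L\times\UU_n$, we can partition $G$ into finitely many classes such that
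\[
\tau(g^{-1}h)\in O\qquad\text{and}\qquad d(\ph(g),\ph(h))\le\alpha
\]
whenever $g$ and $h$ are in the same class. For such $g,h$ we have $g^{-1}h\in N_O$ by \eqref{a2}. Hence $N_O$ is syndetic.

By Lemma \ref{weil}, each $N_O$ is a Bohr neighbourhood, and so is $B_1$. Note that
\begin{equation}\label{twoeps}
\Vert\ph(g)-1\Vert_\op\le2\sin\alpha\le2\eps,\qquad g\in B_1.
\end{equation}

\smallskip
\emph{Step 3: other norms.} Fix a unitarily invariant norm. For a Bohr neighbourhood $B$ put
\[
m(B)=\sup_{g\in B}\Vert\ph(g)-1\Vert<\infty,\qquad m=\inf_Bm(B).
\]
If $g\in B_1$, then $\Vert(\ph(g)+1)^{-1}\Vert_\op\le(2-2\eps)^{-1}$ by \eqref{twoeps}. Hence, by \eqref{n1},
\[
(2-2\eps)\Vert\ph(g)-1\Vert\le\Vert\ph(g)^2-1\Vert\le\Vert\ph(g^2)-1\Vert+\df(\ph).
\]
Taking the supremum over the Bohr neighbourhood $\{g\in B_1\mid g^2\in B\}$ gives $(2-2\eps)m\le m(B)+\df(\ph)$. As $B$ is arbitrary,
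\begin{equation}\label{mbound}
m\le\frac{\df(\ph)}{1-2\eps}.
\end{equation}

\smallskip
\emph{Step 4: averaging.} Let $B\subseteq B_1$ be a Bohr neighbourhood, say $B\supseteq\sigma^{-1}(O)$ with $\sigma\colon G\to K$. We may assume that $\sigma$ has dense image. Choose an open neighbourhood $O_1$ of the identity of $K$ with $O_1O_1^{-1}\subseteq O$. Finitely many of the sets $\sigma(g)O_1$ cover $K$, so there is a Borel map $s\colon K\to G$ with finite range such that
\[
y\in\sigma(s(y))O_1,\qquad y\in K.
\]
For $g\in G$ and $y\in K$, the point $\sigma(g)y$ lies both in $\sigma(gs(y))O_1$ and in $\sigma(s(\sigma(g)y))O_1$. It follows that
\[
s(\sigma(g)y)=g\,s(y)\,b\qquad\text{for some }b\in B.
\]
Thus $f=\ph\circ s$ satisfies
\[
\Vert f(\sigma(g)y)-\ph(g)f(y)\Vert\le2\df(\ph)+m(B)
\]
for every unitarily invariant norm. For the operator norm, the right hand side is at most $4\eps$ by \eqref{twoeps}. Proposition \ref{round} now provides a representation $\rho_B\colon G\to\UU_n$ with
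\[
\dist(\ph,\rho_B)\le(1+24\eps)\big(2\df(\ph)+m(B)\big)
\]
for every unitarily invariant norm.

Order the Bohr neighbourhoods contained in $B_1$ by reverse inclusion, and let $\rho$ be a cluster point of the net $(\rho_B)$ in the compact space $\UU_n^G$. Then $\rho$ is a representation. For each norm, $m(B)$ decreases to $m$ along the net, so \eqref{mbound} yields
\[
\dist(\ph,\rho)\le(1+24\eps)\Big(2+\frac1{1-2\eps}\Big)\df(\ph)\le4\df(\ph).\qedhere
\]
\end{proof}

\begin{rem}
The proof gives the constant $3+O(\eps)$ in place of $4$, and we have not tried to optimize it. Finite dimensionality is essential to the argument, since it is what makes the sets $N_O$ syndetic.
\end{rem}

\section{The zero-two law}

In this section we verify the assumption of Theorem \ref{main} in two situations. The first is immediate.

\begin{proof}[Proof of Theorem \ref{zerotwo}]
Suppose that $\dist_\op(\ph,\sigma)<2-50\eps^2$ for a representation $\sigma\colon G\to\UU_n$. For every $\eta>0$, the set $B_0=\{g\mid\Vert\sigma(g)-1\Vert_\op\le\eta\}$ is a Bohr neighbourhood. If $\eta$ is small enough, then all $g\in B_0$ satisfy
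\[
\Vert\ph(g)-1\Vert_\op\le2-50\eps^2\le2\cos(7\eps)=2\sin\frac{\pi-14\eps}2 .
\]
This means that $\ell(\ph(g))\le\pi-14\eps$, and Theorem \ref{main} applies.
\end{proof}

\begin{rem}\label{sharp}
We always have $\df(\ph)\le3D(\ph)$, so the linear bound is optimal up to the constant. To see that the term $\eps^2$ is needed, let $G$ be the free group on $s,t$. Let $q(g)$ be the number of occurrences of $st$ minus the number of occurrences of $t^{-1}s^{-1}$ in the reduced word $g$. This is one of Brooks' quasimorphisms \cite{brooks}, and $|q(gh)-q(g)-q(h)|\le3$. For odd $k$, the map $\ph=\exp(2\pi iq/k)$ is an $\eps$-representation with $\eps=6\pi/k$. Since $q((sts^{-1}t^{-1})^j)=j$ for $j\ge0$, it takes every $k$-th root of unity as a value on the commutator subgroup, where all characters are trivial. Consequently
\[
D_\op(\ph)=\dist_\op(\ph,1)=2\cos\frac\pi{2k}=2-\frac{\eps^2}{144}+O(\eps^4).
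\]
\end{rem}

One may also try to approximate $\ph$ by corners of larger representations. Recall that $\psi\colon G\to\MM_n$ is positive definite if and only if $\psi(g)=V^*\lambda(g)V$ for a unitary representation $\lambda$ on some Hilbert space $\mathcal H$ and a linear map $V\colon\CC^n\to\mathcal H$. The zero map is positive definite and has distance $1$ from $\ph$. The next theorem shows that slightly more than this trivial approximation already forces $\ph$ to be close to a representation of the same dimension.

\begin{theorem}\label{zeroone}
Let $G$ be a group, let $0<\eps\le\frac1{100}$ and let $\ph\colon G\to\UU_n$ be an $\eps$-representation. Assume that
\[
\dist_\op(\ph,\psi)<1-32\eps^2
\]
for some positive definite map $\psi\colon G\to\MM_n$. Then there is a representation $\rho\colon G\to\UU_n$ such that $\dist(\ph,\rho)\le4\df(\ph)$ for every unitarily invariant norm.
\end{theorem}

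\begin{proof}
Write $\psi=V^*\lambda(\cdot)V$ and $\lambda=\lambda_c\oplus\lambda_w$, where $\lambda_c$ is a direct sum of finite-dimensional representations and $\lambda_w$ has no non-zero finite-dimensional subrepresentation. Accordingly, $\psi=\psi_c+\psi_w$. Put $A=\psi_c(e)\ge0$. Since $1-32\eps^2\le\cos(8\eps)$, there is $\eta>0$ with
\[
\dist_\op(\ph,\psi)+2\eta\le\cos(8\eps).
\]
The representation $\lambda_c$ factors through a strongly continuous representation of a product of groups $\UU_k$. Hence
\[
B=\{x\in G\mid\Vert\psi_c(x)-A\Vert_\op\le\eta\}
\]
is a Bohr neighbourhood.

Call $x$ \emph{good} if $x\in B$ and $\Vert\psi_w(x)\Vert_\op\le\eta$. For such $x$ we have $\Vert\ph(x)-A\Vert_\op\le\cos(8\eps)$. Let $\xi$ be a unit eigenvector of $\ph(x)$ with eigenvalue $e^{it}$, where $|t|\le\pi$. Then $|e^{it}-\langle A\xi,\xi\rangle|\le\cos(8\eps)$. The distance from $e^{it}$ to the half-line $[0,\infty)$ is $|\sin t|$ if $|t|\le\pi/2$, and is $1$ otherwise. In the notation of Lemma \ref{angles}, this shows that
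\[
a(x)\le\pi/2-8\eps\qquad\text{for all good }x.
\]

Choose a Bohr neighbourhood $B_0$ with $B_0B_0\subseteq B$, and a finite set $F$ with $G=FB_0$. Fix $g\in B_0$. Let $\xi_1,\dots,\xi_n$ be the components of $Ve_1,\dots,Ve_n$ in the space of $\lambda_w$. Apply Lemma \ref{mixing} to the vectors $\xi_i$, $\lambda_w(h)\xi_i$ and $\lambda_w(hg^{-1})\xi_i$ for $h\in F$, with $\eta/n$ in place of $\eta$. We obtain $y\in G$ such that
\[
\Vert\psi_w(h^{-1}y)\Vert_\op\le\eta,\qquad\Vert\psi_w(gh^{-1}y)\Vert_\op\le\eta,\qquad h\in F.
\]
For some $h\in F$, the element $x=h^{-1}y$ lies in $B_0$. Then both $x$ and $gx$ are good, and \eqref{a1} gives
\[
a(g)\le a(gx)+a(x)+\alpha\le\pi-16\eps+\alpha\le\pi-14\eps.
\]
Thus Theorem \ref{main} applies.
\end{proof}

\section{Stability with a linear estimate}\label{stab}

We can now answer Question \ref{linq}. The following theorem also extends Theorem \ref{uone} to all dimensions and replaces $\sqrt3$ by the optimal value $2$.

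\begin{theorem}\label{linear}
Let $G$ be a group and let $\fU$ be a family of unitary groups with submultiplicative, unitarily invariant norms. The following are equivalent, where $\ph$ ranges over the maps from $G$ to members of $\fU$.
\begin{enumerate}
\item There are $\eps_1>0$ and $c<2$ such that $\df(\ph)\le\eps_1$ implies $D_\op(\ph)\le c$.
\item The group $G$ is $\fU$-stable.
\item There is $\eps_0>0$ such that $\df(\ph)\le\eps_0$ implies $D(\ph)\le4\df(\ph)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (3) implies (2). By Lemma \ref{norms}(2) we have $D_\op\le D$, so (2) implies (1). Assume (1), and choose $0<\eps_0\le\min\{\eps_1,\frac1{100}\}$ with $50\eps_0^2<2-c$. If $\df(\ph)\le\eps_0$, then $\ph$ is an $\eps_0$-representation by Lemma \ref{norms}(2), and $D_\op(\ph)<2-50\eps_0^2$. So the second alternative of Theorem \ref{zerotwo} holds.
\end{proof}

\begin{cor}\label{ulamcor}
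Let $G$ be a group.
\begin{enumerate}
\item If $G$ is not Ulam stable, then $\kappa(G)=2$.
\item If $G$ is Ulam stable, then it is $\fU$-stable with a linear estimate for every family $\fU$ of submultiplicative, unitarily invariant norms.
\end{enumerate}
\end{cor}

\begin{proof}
If $\kappa(G)<2$, then condition (1) of Theorem \ref{linear} holds for every $\fU$, because $\df_\op\le\df$. Both statements follow.
\end{proof}

Theorem \ref{linear} also removes the qualifier ``with a linear estimate'' from known results. For a countable group, $\fU$-stability with a linear estimate is equivalent to the defect diminishing property, and to the vanishing in asymptotic cohomology of all Ulam classes supported on $\fU$; see \cite[Theorems 2.3.11 and 4.2.4]{glmr} and \cite[Section 2]{fr}. It also passes from a coamenable subgroup to the ambient group \cite[Proposition 1.5]{fr}. We obtain the following.

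\begin{cor}
A countable group is $\fU$-stable if and only if all its Ulam classes supported on $\fU$ vanish. A countable group with a $\fU$-stable coamenable subgroup is $\fU$-stable.
\end{cor}

Finally, we show that the operator norm cannot be replaced by a Schatten norm $\Vert T\Vert_p=\Tr(|T|^p)^{1/p}$ in the hypothesis of Corollary \ref{ulamcor}(2).

\begin{theorem}\label{example}
There is a countable group which is not Ulam stable, but which is stable with respect to the family $\{(\UU_n,\Vert\cdot\Vert_p)\}_{n\ge1}$ for every $1\le p<\infty$.
\end{theorem}

\begin{proof}
Identify the real projective line with $\RR/\ZZ$, so that $t$ corresponds to the line through $(\cos\pi t,\sin\pi t)$. Let $\Gamma$ be the group of all homeomorphisms of $\RR$ that lift elements of $\mathrm{PSL}_2(\QQ)$, and let $z\in\Gamma$ be the translation by $1$, which is central. The stabilizers $A$ of $0$ and $A'$ of $\frac12$ map isomorphically onto the upper and lower triangular subgroups. Let $U\le A$ and $U'\le A'$ be their unipotent subgroups, both isomorphic to $\QQ$. Gaussian elimination shows that $\Gamma=UU'UU'\langle z\rangle$. In the identity
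\[
\begin{pmatrix}1&-1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\1&1\end{pmatrix}\begin{pmatrix}1&-1\\0&1\end{pmatrix}=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\]
the lifts of the three factors to $U$, $U'$ and $U$ move $0$ successively to $0$, $\frac14$ and $\frac12$. Their product is therefore the translation by $\frac12$, and $z\in(UU'U)^2$.

For $m\ge2$, let $\Gamma_m=\Gamma/\langle z^m\rangle$ and choose a prime $k_m\ge m^m$. Define
\[
G=\bigoplus_{m\ge2}\Gamma_m\wr\ZZ/k_m=H\rtimes C,
\]
where $H=\bigoplus_m\Gamma_m^{k_m}$ and $C=\bigoplus_m\ZZ/k_m$. Write $z_i$ for the copy of $z$ in the $i$-th factor of $H$, and $z_J=\prod_{i\in J}z_i$ for a finite set $J$ of factors. Let $\mathbf A,\mathbf A',\mathbf U,\mathbf U',\mathbf Z\le H$ be the direct sums, over all factors, of the images of $A,A',U,U',\langle z\rangle$. Then
\begin{equation}\label{width}
H=\mathbf U\mathbf U'\mathbf U\mathbf U'\mathbf Z,\qquad z_J\in(\mathbf U\mathbf U'\mathbf U)^2.
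\end{equation}

Every representation $\rho\colon A\to\UU_n$ is trivial on $U$. Indeed, each $u\in U$ is conjugate to $u^4$ in $A$, so the fourth power map permutes the eigenvalues of $\rho(u)$. Hence $\rho(u)^N=1$ for $N=\prod_{j\le n}(4^j-1)$, and $U$ is divisible. It follows that all finite-dimensional unitary representations of $\mathbf A$ are trivial on $\mathbf U$, and likewise for $\mathbf A'$ and $\mathbf U'$. By \eqref{width}, those of $G$ are trivial on $H$.

\smallskip
\emph{The group $G$ is not Ulam stable.} For $\gamma,\gamma'\in\Gamma$ we have $|\gamma\gamma'(0)-\gamma(0)-\gamma'(0)|\le1$. So $\omega_m(\gamma)=\exp(2\pi i\gamma(0)/m)$ is a well-defined map on $\Gamma_m$ with defect at most $2\pi/m$. Let $S$ be the cyclic shift of $\CC^{k_m}$. Composing the projection of $G$ onto $\Gamma_m\wr\ZZ/k_m$ with
\[
((\gamma_i)_i,t)\longmapsto\diag(\omega_m(\gamma_i))\,S^t
\]
gives a $(2\pi/m)$-representation $\ph_m$ of $G$. If $m$ is even and $i$ is a factor in the $m$-th block, then $\ph_m(z_i^{m/2})$ has the eigenvalue $-1$. Since $z_i\in H$, we get $D_\op(\ph_m)=2$.

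\smallskip
\emph{The group $G$ is stable for $\Vert\cdot\Vert_p$.} By the choice of $k_m$,
\[
c_p=\inf_{m\ge2}\frac4m\Big(\frac{k_m}2\Big)^{1/p}>0.
\]
Let $\ph\colon G\to\UU_n$ have defect less than $\eps$ for $\Vert\cdot\Vert_p$, where $\eps<\min\{\frac1{200},\frac{c_p}{34}\}$. By Theorems \ref{kazhdan} and \ref{zerotwo}, the restriction of $\ph$ to any amenable subgroup is within $4\eps$ of a representation for $\Vert\cdot\Vert_p$. Applying this to the solvable groups $\mathbf A$ and $\mathbf A'$, we find that $\Vert\ph(u)-1\Vert_p\le4\eps$ for $u\in\mathbf U\cup\mathbf U'$. By \eqref{width}, $\Vert\ph(z_J)-1\Vert_p\le30\eps$ for all $J$. Let $\rho$ be a representation of the solvable group $\mathbf Z\rtimes C$ within $4\eps$ of $\ph$. Then
\begin{equation}\label{central}
\Vert\rho(z_J)-1\Vert_p\le34\eps<\min\{\sqrt3,c_p\}\qquad\text{for all }J.
\end{equation}

We claim that $\rho$ is trivial on $\mathbf Z$. Otherwise, some character $\chi$ occurring in $\rho|_{\mathbf Z}$ is non-trivial on the $m$-th block for some $m$. The numbers $\chi(z_i)$ for $i$ in this block are $m$-th roots of unity, not all equal to $1$.

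If they are all equal to the same $\zeta$, then $|\zeta^j-1|\ge\sqrt3$ for some $j<m\le k_m$. A subset $J$ of the block of size $j$ violates \eqref{central}.

If they are not all equal, then the $k_m$ cyclic shifts of $\chi$ are distinct, because $k_m$ is prime, and all of them occur in $\rho|_{\mathbf Z}$. Let $J$ be a uniformly random subset of the block. Each shift takes a value different from $1$ at $z_J$ with probability at least $\frac12$, and such a value has distance at least $2\sin(\pi/m)\ge4/m$ from $1$. Hence some $J$ satisfies
\[
\Vert\rho(z_J)-1\Vert_p^p\ge\frac{k_m}2\Big(\frac4m\Big)^p\ge c_p^p,
\]
again contradicting \eqref{central}. This proves the claim.

Thus $\Vert\ph(x)-1\Vert_p\le4\eps$ for $x\in\mathbf Z$, and \eqref{width} gives $\Vert\ph(h)-1\Vert_p\le25\eps$ for $h\in H$. The representation $hc\mapsto\rho(c)$ of $G=H\rtimes C$ is therefore within $30\eps$ of $\ph$.
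\end{proof}

\begin{thebibliography}{99}

\bibitem{bm} O. Becker and J. Mosheiff, \emph{Abelian groups are polynomially stable}, Int. Math. Res. Not. IMRN (2021), no.~20, 15574--15632.

\bibitem{brad} H. Bradford, \emph{Groups with arbitrarily poor permutation stability}, arXiv:2604.14903.

\bibitem{brooks} R. Brooks, \emph{Some remarks on bounded cohomology}, Riemann surfaces and related topics, Ann. of Math. Stud. 97, Princeton Univ. Press, 1981, 53--63.

\bibitem{bot} M. Burger, N. Ozawa and A. Thom, \emph{On Ulam stability}, Israel J. Math. \textbf{193} (2013), 109--129.

\bibitem{chp} G. Conant, E. Hrushovski and A. Pillay, \emph{Compactifications of pseudofinite and pseudo-amenable groups}, arXiv:2308.08440.

\bibitem{dot} M. De Chiffre, N. Ozawa and A. Thom, \emph{Operator algebraic approach to inverse and stability theorems for amenable groups}, Mathematika \textbf{65} (2019), 98--118.

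\bibitem{fr} F. Fournier-Facio and B. Rangarajan, \emph{Ulam stability of lamplighters and Thompson groups}, arXiv:2301.03970.

\bibitem{glmr} L. Glebsky, A. Lubotzky, N. Monod and B. Rangarajan, \emph{Asymptotic cohomology and uniform stability for lattices in semisimple groups}, arXiv:2301.00476.

\bibitem{kaz} D. Kazhdan, \emph{On $\varepsilon$-representations}, Israel J. Math. \textbf{43} (1982), 315--323.

\bibitem{oai} OpenAI, \emph{Strong Ulam stability characterizes amenability}, preprint, 2026, available at github.com/openai/math.

\bibitem{rolli} P. Rolli, \emph{Quasi-morphisms on free groups}, arXiv:0911.4234.

\bibitem{shtern} A. I. Shtern, \emph{Rigidity and approximation of quasirepresentations of amenable groups}, Math. Notes \textbf{65} (1999), 760--769.

\bibitem{ulam} S. M. Ulam, \emph{A collection of mathematical problems}, Interscience, New York, 1960.

\bibitem{weil} A. Weil, \emph{Sur les espaces \`a structure uniforme et sur la topologie g\'en\'erale}, Hermann, Paris, 1937.

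\end{thebibliography}

\end{document}
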